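\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}

\newcommand\bZ{{\mathbb Z}}
\newcommand\cB{{\mathcal B}}
\newcommand\cH{{\mathcal H}}
\newcommand\cT{{\mathcal T}}
\newcommand\cU{{\mathcal U}}
\newcommand\ol{\overline}

\title{Polynomial growth and rigidity of quantum isometry groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
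\maketitle

\begin{abstract}
We prove a quantum version of the theorem of Gromov and Trofimov on polynomial growth. If a connected, locally finite graph of polynomial growth is homogeneous under its quantum isometry group, then its vertices split into finite blocks which that quantum group permutes classically, through a virtually nilpotent group. For graphs obeying a common polynomial growth bound, finite ones included, the blocks have uniformly bounded size. The conclusion fails for some graphs of intermediate growth. The results are deduced from a form of Gromov's theorem that assumes no symmetry at all: an association scheme of polynomial growth is, modulo finite blocks, the orbital scheme of a virtually nilpotent group.
\end{abstract}

\section*{Introduction}

A metric space can have many more symmetries in the sense of quantum groups than in the ordinary sense. The basic example is Wang's quantum permutation group $S_n^+$ \cite{wang}. It is the quantum isometry group of $n$ equidistant points \cite{ban}, and it is infinite as soon as $n\ge 4$. Against this stands a series of rigidity theorems, which say that the following kinds of quantum symmetry are always classical:
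\begin{enumerate}[(1)]
\item smooth actions of compact quantum groups on closed connected manifolds \cite{gafa,final};
\item isometric actions, in the sense of \cite{metric}, on the geodesic metric space of a compact connected Riemannian manifold \cite{cg};
\item actions of semisimple complex Hopf algebras on commutative domains \cite{ew}.
\end{enumerate}

In each case the hypothesis concerns the fine structure of the space. Some such hypothesis is needed, since genuine quantum groups do act faithfully on connected compact spaces \cite{huang}. Chirvasitu and Goswami \cite{cg} also consider spaces which are only assumed to be homogeneous in a weak sense, namely to carry a measure giving equal mass to balls of equal radius. They show that a compact space of this kind has a quantum isometry group, and observe that it need not be classical. This raises the question of how far from classical it can be. Are the quantum symmetries of a homogeneous space local accidents, or can they be present at every scale?

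We answer this for discrete spaces of polynomial growth, with no assumption on their local structure. Our spaces are connected, locally finite graphs with their path metric. Rollier and Vaes \cite{rv} showed that each of these has a locally compact quantum isometry group. We call the graph {\it quantum homogeneous} if this quantum group acts transitively (Definition~\ref{def.qiso}). The main result is the following (Theorem~\ref{th.quantum}).

\begin{theorem}\label{th.intro1}
Let $X$ be a quantum homogeneous graph of polynomial growth. There is a partition of $X$ into finite blocks, preserved by all quantum isometries, such that the induced action on the set of blocks is classical. That action factors through a finitely generated virtually nilpotent group, which permutes the blocks transitively with finite stabilizers.
\end{theorem}

For ordinary transitive actions this is Trofimov's extension \cite{trof} of Gromov's theorem \cite{grom}. Those theorems cannot be applied to $X$, because its ordinary isometry group may have only finite orbits (Example~\ref{ex.defect}). The same example shows that the blocks are necessary. Moreover, polynomial growth cannot be weakened to subexponential growth (Example~\ref{ex.lamp}).

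There is also a uniform statement, which has content for finite metric spaces and hence for compact quantum groups (Theorem~\ref{th.uniform}).

\begin{theorem}\label{th.intro2}
For all $C,a>0$ there are $R$ and $M$ with the following property. If the balls of radius $k$ in a quantum homogeneous graph, finite or infinite, have at most $Ck^a$ points for $1\le k\le R$, then its quantum isometry group acts classically on some invariant partition into blocks of at most $M$ points.
\end{theorem}

Among the consequences (Corollaries~\ref{cor.infinite} and~\ref{cor.tori}):
\begin{itemize}
\item A quantum homogeneous graph of polynomial growth is quasi-isometric to a nilpotent group, and its degree of growth is an integer.
\item No Cayley graph of a torsion-free virtually nilpotent group has genuine quantum symmetries, and every graph quantum isometric to it is isomorphic to it.
\item Scaling limits of finite quantum homogeneous graphs with a common polynomial growth bound are tori.
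\end{itemize}

The proofs use very little about quantum groups. They rest on a strengthening of the equal-mass condition of \cite{cg}: the pairs of points of $X$ can be colored so that the number of triangles with prescribed colors on a given base depends only on the color of the base. In other words, $X$ carries an association scheme. We show that under polynomial growth this numerical regularity already forces actual symmetry (Theorem~\ref{th.scheme}).

\begin{theorem}\label{th.intro3}
A locally finite, finitely generated association scheme of polynomial growth has a quotient with finite blocks whose relations are the orbits on pairs of a finitely generated virtually nilpotent group, acting transitively with finite stabilizers.
\end{theorem}

We know of no earlier result of this kind, for quantum groups or for schemes. Since no group is given, one has to be constructed. Say that a point $z$ distinguishes $y$ from $y'$ if it sees them in different colors. If a single $z$ distinguishes all points of a ball, then the colors seen from $z$ are coordinates on that ball, and such coordinates produce both classical symmetries and commutation relations. The main step is to show that finitely many colors of pairs which a positive proportion of points fail to distinguish can only generate finite blocks. If such a block were infinite, we would map it to a Euclidean space. A point failing to distinguish $y$ from $y'$ then yields a point on the perpendicular bisector of their images, and these bisectors can be put in general position.

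Several ingredients come from elsewhere. The Euclidean map adapts Ozawa's proof \cite{oz} of Gromov's theorem, which follows Kleiner's \cite{kl} in using harmonic maps; the estimates go back to \cite{ek,bdky,lp}. Counting distinguishing points is an idea of Babai \cite{babai}, and Muzychuk and Ponomarenko \cite{mp} used it to show that certain finite schemes come from groups. The link between quantum automorphisms and schemes is due to Lupini, Man\v{c}inska and Roberson \cite{lmr}. Our commutation lemma is in the style of Schmidt \cite{schmidt}; see also \cite{mar}. The final finiteness argument is modeled on Milnor's \cite{milnor}. Trofimov's theorem is used, once the group has been built, and is not reproved.

The paper is organized as follows.

Section~\ref{se.prel} collects definitions and passes from quantum isometries to colorings.

In Section~\ref{se.eucl} we construct the Euclidean maps.

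Section~\ref{se.scheme} proves the structure theorem for schemes.

Finally, Section~\ref{se.quantum} contains the rigidity theorems, their consequences and the examples.

\section{Preliminaries}\label{se.prel}

\subsection{Notational conventions}

Graphs are non-empty, simple, connected and locally finite, and are identified with their vertex sets. We write $d$ for the path metric, $E$ for the adjacency relation and $B(x,k)$ for closed balls. A graph has {\it polynomial growth} if $|B(x,k)|\le Ck^a$ for some $C,a$ and all $k\ge1$.

For a relation $R$ we put $xR=\{y\ |\ (x,y)\in R\}$ and write $R^*$ for its transpose. The composition $RR'$ is defined by $x(RR')=\bigcup_{z\in xR}zR'$. The classes of an equivalence relation $N$ are its {\it blocks}, and $\ol x$ is the block of $x$. Two distinct blocks are adjacent in $X/N$ if they contain adjacent points.

\subsection{Quantum isometries}

\begin{definition}\label{def.qiso}
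A {\it quantum isometry} from $X$ to $X'$ is a matrix $u=(u_{xx'})_{x\in X,x'\in X'}$ of projections on a non-zero Hilbert space, whose rows and columns sum strongly to $1$, and such that
\[
u_{xx'}u_{yy'}=0\quad\text{whenever}\quad d(x,y)\ne d(x',y').
\]
If the same holds with a function $r$ in place of $d$, we say that $u$ {\it preserves} $r$. We call $u$ {\it classical} if its entries commute.

A graph $X$ is {\it quantum homogeneous} if for all $x,x'\in X$ some quantum isometry of $X$ has $u_{xx'}\ne0$.
\end{definition}

The displayed condition is equivalent to $u$ intertwining the adjacency matrices. Indeed, if $Tu=uT'$, multiply the $(x,y')$ entry by $u_{xx'}$ on the left and by $u_{yy'}$ on the right to get $(T_{xy}-T'_{x'y'})u_{xx'}u_{yy'}=0$, and apply this to the powers of the adjacency matrices. The converse is immediate. Thus the quantum isometries of $X$ are the representations of the function algebra of the quantum group constructed in \cite{rv}; see also \cite{voigt}. For finite $X$ the condition says that $u$ commutes with the distance matrix, which is the notion of isometric action in \cite{ban,metric,cg}.

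\begin{remark}\label{re.char}
Let $u$ be classical and let $\chi$ be a character of the $C^*$-algebra generated by its entries, with $\chi(u_{xx'})=1$. For every $y$ the sum $u_{xx'}=\sum_{y'}u_{xx'}u_{yy'}$ is finite, and likewise with the roles of $y$ and $y'$ exchanged. So $\chi(u_{y,gy})=1$ defines a bijection $g$ with $gx=x'$. It preserves every function that $u$ preserves.
\end{remark}

\subsection{Coherent graphs}

\begin{definition}\label{def.coh}
A {\it coherent graph} is a graph $X$ with a map $r$ from $X\times X$ onto a set of {\it colors}, such that
\begin{enumerate}[(a)]
\item $r(x,y)$ determines $d(x,y)$ and $r(y,x)$;
\item $r(x,x)$ does not depend on $x$;
\item for all colors $s,t$ the number
\[
p^v_{st}=|\{z\ |\ r(x,z)=s,\ r(z,y)=t\}|
\]
depends only on $s$, $t$ and $v=r(x,y)$.
\end{enumerate}
Two coherent graphs have the {\it same parameters} if they have the same colors, with the same lengths and the same numbers $p^v_{st}$.
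\end{definition}

This is an association scheme \cite{zie} with finite valencies, together with a finite symmetric generating set. We identify a color $s$ with the relation $r^{-1}(s)$. By (b) and (c) the number $|xs|$ does not depend on $x$. So every color occurs at every point, there are finitely many colors of each length, and balls of equal radius have equal size.

A function or relation on $X\times X$ is {\it invariant} if it depends only on the color. Condition (c) will be used in two forms.
\begin{itemize}
\item If $r(x,y)=r(x',y')$, then for every $z$ there is a $z'$ with $r(x',z')=r(x,z)$ and $r(z',y')=r(z,y)$.
\item Every {\it triangle sum}, that is, every finitely supported sum
\[
\sum_z F\big(r(x,z),r(z,y),r(x,y)\big),
\]
is an invariant function of $(x,y)$.
\end{itemize}
In particular, compositions of invariant relations are invariant. For the condition on $d$ in (a) it is therefore enough that equality and adjacency be invariant.

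The next lemma is the Weisfeiler--Leman refinement; for finite graphs compare \cite{lmr}.

\begin{lemma}\label{le.wl}
Every graph has a canonical coloring $r$, satisfying (a) and (c), which is preserved by all quantum isometries between graphs. If $X$ is quantum homogeneous then $r$ makes it a coherent graph, and every graph quantum isometric to $X$ is coherent with the same parameters.
\end{lemma}
\begin{proof}
Let $r_0=d$. Let $r_{k+1}(x,y)$ record $r_k(x,y)$, $r_k(y,x)$ and, for all $s,t$, the size of the finite set
\[
Z=\{z\ |\ r_k(x,z)=s,\ r_k(z,y)=t\}.
\]
Put $r=(r_k)_{k\ge0}$. Condition (a) is clear. The set counted in (c) is a decreasing intersection of finite sets $Z$ whose sizes are recorded in $r(x,y)$, so (c) holds.

Suppose that $u$ preserves $r_k$, and let $Z'$ be the set defined like $Z$ from $(x',y')$. Then
\[
|Z|\,u_{xx'}u_{yy'}=\sum_{z\in Z,\ z'\in Z'}u_{xx'}u_{zz'}u_{yy'}=|Z'|\,u_{xx'}u_{yy'}.
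\]
Together with taking adjoints, this shows that $u$ preserves $r_{k+1}$. Hence it preserves $r$.

In particular $u_{xx'}\ne0$ implies $r(x,x)=r(x',x')$, which gives (b) for quantum homogeneous $X$ and for all graphs quantum isometric to it. For each pair $(x,y)$ there is a pair $(x',y')$ with $u_{xx'}u_{yy'}\ne0$, and conversely. So the same colors occur in both graphs, and the parameters can be read off from the colors.
\end{proof}

\subsection{Quotients}

Let $N$ be an invariant equivalence relation on a coherent graph $X$. Its blocks all have the same cardinality. We call $N$ {\it normal} if $Ns=sN$ for every color $s$. Equivalently,
\begin{equation}\label{eq.lift}
(x,x')\in N,\quad y\in xs\quad\Longrightarrow\quad (y,y')\in N\ \text{ for some }y'\in x's.
\end{equation}
If this holds at least for the colors of length $1$, we say that {\it edges lift}. Paths in $X/N$ then lift to $X$ from any starting point. So balls map onto balls, and polynomial growth passes to $X/N$. If in addition the blocks have diameter at most $m$, then
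\begin{equation}\label{eq.rough}
d(x,y)-m\le d(\ol x,\ol y)\le d(x,y).
\end{equation}

\begin{lemma}\label{le.quot}
If $N$ is normal or has finite blocks, the relations $NsN$ make $X/N$ a coherent graph. Its parameters depend only on those of $X$ and on the set of colors contained in $N$.
\end{lemma}
\begin{proof}
The relation $NsN$ is invariant. If it meets $t$ then it contains $t$, and $NtN$ meets and hence contains $s$. So these relations partition $X\times X$. In either case $xNsN$ consists of finitely many blocks.

We must count the blocks $\ol z$ with $(x,z)\in NsN$ and $(z,y)\in NtN$. If the blocks are finite, count the points $z$ and divide by the size of a block. If $N$ is normal, every block in $xNsN=xsN$ meets $xs$ in exactly $\sum_{w\subseteq N}p^s_{sw}$ points; count the points $z\in xs$ with $(z,y)\in NtN$ and divide by this number. In both cases the result is an invariant function of $(x,y)$ which depends only on $(\ol x,\ol y)$. It is therefore constant on each $NvN$.
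\end{proof}

\begin{lemma}\label{le.ubar}
Let $N$ have finite blocks and let $u$ be a quantum isometry of $X$ preserving $r$. Then
\[
\ol u_{\ol x\,\ol y}:=\sum_{y'\in\ol y}u_{xy'}
\]
is a well-defined quantum isometry of $X/N$, and it preserves the coloring of $X/N$.
\end{lemma}
\begin{proof}
If $x_1,x_2$ lie in the same block, then
\[
\sum_{y_1\in\ol y}u_{x_1y_1}=\sum_{y_1,y_2\in \ol y}u_{x_1y_1}u_{x_2y_2}=\sum_{y_2\in\ol y}u_{x_2y_2},
\]
because $u$ preserves $N$. So $\ol u$ is well defined, and its rows are partitions of unity. Similarly $\sum_{x'\in\ol x}u_{x'y}$ depends only on $\ol x$ and $\ol y$. Summing over $\ol x\times\ol y$ and using $|\ol x|=|\ol y|$ shows that it equals $\ol u_{\ol x\,\ol y}$. So the columns are partitions of unity too. The last assertion follows by expanding a product of two entries.
\end{proof}

\subsection{Vertex-transitive graphs of polynomial growth}

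\begin{theorem}[Trofimov \cite{trof}]\label{th.trof}
Let $X$ be a vertex-transitive graph of polynomial growth. There is a partition of $X$ into finite blocks, invariant under $\mathrm{Aut}(X)$, such that the group induced on the set of blocks is finitely generated and virtually nilpotent, and has finite stabilizers.
\end{theorem}

Finitely generated virtually nilpotent groups are finitely presented, and their subgroups are finitely generated. We also need the following standard fact \cite{ch}. If a finitely presented group acts on a graph transitively and with finite stabilizers, then the graph is quasi-isometric to the group and is {\it coarsely simply connected}. This means that for some $\ell$, attaching discs along all closed paths of length at most $\ell$ gives a simply connected complex.

\section{Maps to Euclidean space}\label{se.eucl}

Throughout this section $X$ is a coherent graph of polynomial growth with more than one vertex. Our goal is the following.

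\begin{proposition}\label{pr.eucl}
If $X$ is infinite, there are a finite-dimensional Euclidean space $V\ne0$ and a map $\Phi:X\to V$ such that
\begin{enumerate}[(1)]
\item $\|\Phi(x)-\Phi(y)\|$ is invariant;
\item the function $\langle\xi,\Phi(\cdot)\rangle$ is unbounded for every non-zero $\xi\in V$.
\end{enumerate}
\end{proposition}

We need some preparation. Let $P$ be the lazy random walk: $P(x,x)=1/2$, and $P(x,y)=\theta$ for adjacent $x,y$, where $1/\theta$ is twice the degree. The kernels $P^n$ are symmetric and invariant, and $0\le P\le1$ on $\ell^2(X)$.

\begin{lemma}\label{le.entropy}
There are a constant $K$ and an infinite set $\cT$ of positive integers such that, for $n\in\cT$ and $d(x,y)\le1$,
\begin{equation}\label{eq.entropy}
\sum_z\frac{\big(P^n(y,z)-P^{n+1}(x,z)\big)^2}{P^n(y,z)+P^{n+1}(x,z)}\le\frac K{n+1},
\end{equation}
where $0/0=0$. Moreover $\|P^n(x,\cdot)-P^n(y,\cdot)\|_1\to0$ as $n\to\infty$, for all $x,y\in X$.
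\end{lemma}
\begin{proof}
The entropy $H_n$ of $P^n(x,\cdot)$ does not depend on $x$, and $H_n\le\log|B(x,n)|=O(\log n)$. So $(n+1)(H_{n+1}-H_n)$ is bounded above on some infinite set $\cT$. We have
\[
H_{n+1}-H_n=\sum_yP(x,y)\sum_zP^n(y,z)\log\frac{P^n(y,z)}{P^{n+1}(x,z)}.
\]
For probability vectors $\alpha,\beta$,
\[
\sum\alpha\log\frac\alpha\beta\ \ge\ \sum\big(\sqrt\alpha-\sqrt\beta\big)^2\ \ge\ \frac12\sum\frac{(\alpha-\beta)^2}{\alpha+\beta}.
\]
Since $P(x,y)\ge\theta$ when $d(x,y)\le1$, this gives \eqref{eq.entropy}.

By Cauchy--Schwarz, both $P^n(y,\cdot)$ and $P^n(x,\cdot)$ are then within $\sqrt{2K/(n+1)}$ of $P^{n+1}(x,\cdot)$ in $\ell^1$. The distance $\|P^n(x,\cdot)-P^n(y,\cdot)\|_1$ is non-increasing in $n$, so it tends to $0$ for adjacent $x,y$. By connectedness it does so for all $x,y$.
\end{proof}

\begin{lemma}\label{le.harm}
If $X$ is infinite, there is a map $\Psi$ from $X$ to a real Hilbert space $\cH$ such that $\|\Psi(x)-\Psi(y)\|$ is invariant and, for all $x$,
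\[
\sum_yP(x,y)\Psi(y)=\Psi(x),\qquad\sum_yP(x,y)\|\Psi(y)-\Psi(x)\|^2=1.
\]
\end{lemma}
\begin{proof}
Let $\mu$ be the spectral measure of $P$ at $\delta_x$. It does not depend on $x$. Since $P^{2n}(x,x)\ge1/|B(x,n)|$, the support of $\mu$ contains $1$. Since $X$ is infinite and connected, $P$ fixes no non-zero vector of $\ell^2(X)$, so $\mu(\{1\})=0$. It follows that
\[
a_n=\int\lambda^{2n}(1-\lambda)\,\mathrm d\mu,\qquad b_n=\int\lambda^{2n}(1-\lambda)^2\,\mathrm d\mu
\]
satisfy $a_n>0$ and $b_n/a_n\to0$.

The maps $\Psi_n(x)=(2a_n)^{-1/2}P^n(x,\cdot)\in\ell^2(X)$ have invariant distances and satisfy the second identity. The error in the first identity has squared norm $b_n/(2a_n)$. The second identity also makes the $\Psi_n$ uniformly Lipschitz. Fix $o\in X$, and let $\Psi$ be the limit of $\Psi_n-\Psi_n(o)$ in a Hilbert space ultrapower.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr.eucl}]
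Take $\Psi$ from Lemma~\ref{le.harm} and consider the covariance operators
\[
\Sigma_n(x)\xi=\frac1n\sum_zP^n(x,z)\,\langle\xi,\Psi(z)-\Psi(x)\rangle\,\big(\Psi(z)-\Psi(x)\big).
\]
Along the random walk $\Psi$ is a martingale, so
\[
\Sigma_n(x)=\frac1n\sum_{i<n}\sum_yP^i(x,y)\,\Sigma_1(y).
\]
Hence $\Sigma_n(x)$ is positive of trace $1$, and Lemma~\ref{le.entropy} gives $\|\Sigma_n(x)-\Sigma_n(y)\|\to0$. Fix a non-principal ultrafilter on $\cT$ and let $\Sigma$ be the weak limit of $\Sigma_{n+1}(x)$ along it. This operator does not depend on $x$. It is positive of trace at most $1$, and therefore compact.

{\bf Claim 1: $\Sigma\ne0$.} Choose adjacent $x,y$ with $\eta=\Psi(y)-\Psi(x)\ne0$. The function $f(z)=\langle\eta,\Psi(z)-\Psi(x)\rangle$ is harmonic, so
\[
\|\eta\|^2=f(y)-f(x)=\sum_z\big(P^n(y,z)-P^{n+1}(x,z)\big)f(z).
\]
Now use Cauchy--Schwarz, \eqref{eq.entropy} and the bound $P^n(y,z)\le\theta^{-1}P^{n+1}(x,z)$. For $n\in\cT$ we get
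\[
\|\eta\|^4\le K(1+\theta^{-1})\,\langle\Sigma_{n+1}(x)\eta,\eta\rangle,
\]
and the claim follows in the limit.

For a bounded self-adjoint operator $T$ on $\cH$ put
\[
q_T(x,y)=\big\langle T(\Psi(y)-\Psi(x)),\Psi(y)-\Psi(x)\big\rangle.
\]

{\bf Claim 2: $q_T$ is invariant whenever $T$ is a power of $\Sigma$.} This holds for $T=1$. Assume it for $T=\Sigma^j$, and write $\eta=\Psi(y)-\Psi(x)$. Then $q_{\Sigma T}(x,y)$ is the limit of
\[
\frac1{n+1}\sum_zP^{n+1}(x,z)\,\langle T\eta,\Psi(z)-\Psi(x)\rangle\,\langle\eta,\Psi(z)-\Psi(x)\rangle.
\]
By polarization,
\[
2\langle T\eta,\Psi(z)-\Psi(x)\rangle=q_T(x,y)+q_T(x,z)-q_T(z,y),
\]
and the same holds with $1$ in place of $T$. So $q_{\Sigma T}$ is a limit of triangle sums, which proves the claim.

Let $V$ be the eigenspace of $\Sigma$ for the eigenvalue $\|\Sigma\|$. It is non-zero and finite-dimensional. The projection $Q$ onto $V$ is the norm limit of $(\Sigma/\|\Sigma\|)^j$, so $q_Q$ is invariant. This is (1) for $\Phi=Q\Psi$. If $\xi\in V$ and $\langle\xi,\Phi(\cdot)\rangle=\langle\xi,\Psi(\cdot)\rangle$ is bounded, then $\langle\Sigma_n(x)\xi,\xi\rangle\to0$. Thus $\langle\Sigma\xi,\xi\rangle=0$ and $\xi=0$. This is (2).
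\end{proof}

\section{Coherent graphs of polynomial growth}\label{se.scheme}

\begin{definition}\label{def.sep}
A color $v=r(x,z)$ is {\it $k$-separating} if $r(\cdot,z)$ is injective on $B(x,k)$.
\end{definition}

This does not depend on the choice of $(x,z)\in v$. Indeed, it says that for each color $t$ the sum of the $p^v_{st}$, over the colors $s$ of length at most $k$, is at most $1$. Here is the precise form of Theorem~\ref{th.intro3}.

\begin{theorem}\label{th.scheme}
Let $X$ be a coherent graph of polynomial growth. There is a normal invariant equivalence relation $N$ with finite blocks such that $\ol X=X/N$ has the following properties.
\begin{enumerate}[(1)]
\item It has a $k$-separating color for every $k$.
\item The group $G$ of its color-preserving permutations is transitive on each color.
\item $G$ is finitely generated and virtually nilpotent, and has finite stabilizers.
\item Every coherent graph with the same parameters as $\ol X$ is isomorphic to $\ol X$.
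\end{enumerate}
\end{theorem}

We will first obtain an $N$ that is only a union of relations with finite blocks. For an invariant equivalence relation $N$, let $N_k$ be the equivalence relation generated by
\[
\{(x,y)\in N\ |\ d(x,y)\le k\}.
\]
It is invariant. Call $N$ {\it elliptic} if every $N_k$ has finite blocks.

\subsection{Distinguishing points}

The heart of the matter is the following.

\begin{proposition}\label{pr.sep}
Let $X$ be a coherent graph of polynomial growth on which equality is the only normal elliptic invariant equivalence relation. Then $X$ has a $k$-separating color for every $k$.
\end{proposition}

We may assume that $|X|>1$. Fix a non-principal ultrafilter on the positive integers, and for $Z\subseteq X$ let $\nu(Z)$ be the limit along it of $\sum_{z\in Z}P^n(x,z)$. This is a finitely additive probability measure on $X$. By Lemma~\ref{le.entropy} it does not depend on $x$. Put
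\[
Z(y,y')=\{z\ |\ r(y,z)=r(y',z)\},\qquad c(y,y')=\nu\big(Z(y,y')\big).
\]
Computing $\nu$ at the base point $y$ exhibits $c$ as a limit of triangle sums. So $c$ is invariant, and it is clearly symmetric.

\begin{lemma}\label{le.bisect}
Let $R$ be a finite symmetric union of colors on which $c>0$. Then the equivalence relation generated by $R$ has finite blocks.
\end{lemma}
\begin{proof}
Suppose that $Y$ is an infinite block. Give $Y$ the coloring of $X$, and join distinct points that are related by $R$. This makes $Y$ a coherent graph. It has polynomial growth, because the colors in $R$ have bounded length. Let $\Phi:Y\to V$ be given by Proposition~\ref{pr.eucl} and put $D(x,y)=\|\Phi(x)-\Phi(y)\|^2$.

Since $\Phi$ is not constant, $D$ is non-zero on some color $s\subseteq R$. For $y\in Y$ and $y'\in ys$, let $H(y,y')\subset V$ be the hyperplane of points equidistant from $\Phi(y)$ and $\Phi(y')$. Fix $w\in Y$.

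{\bf Claim 1: for each $z\in X$ there is a point $m_z\in V$ which lies on $H(y,y')$ whenever $z\in Z(y,y')$.} Note that $z$ need not belong to $Y$. The set
\[
A=\{a\in Y\ |\ r(a,z)=r(w,z)\}
\]
is finite and non-empty. Let $m_z$ be the average of $\Phi$ over $A$. For $y\in Y$,
\[
\sum_{a\in A}D(y,a)=|A|\,\|\Phi(y)-m_z\|^2+\text{constant}.
\]
Both the condition $a\in Y$ and the value $D(y,a)$ are determined by $r(y,a)$. So the left-hand side is a triangle sum in $X$, and depends only on $r(y,z)$. The claim follows.

{\bf Claim 2: there are hyperplanes $H(y,y')$ arbitrarily far from $\Phi(w)$.} The distance in question is
\begin{equation}\label{eq.dist}
\frac{|D(w,y)-D(w,y')|}{2\sqrt{D(y,y')}},
\end{equation}
which depends only on the colors of the triangle $(w,y,y')$. Fix one pair $(y_0,y_0')\in s$ in $Y$. By Proposition~\ref{pr.eucl}(2), the quantity $D(w_0,y_0)-D(w_0,y_0')$ is unbounded as $w_0$ ranges over $Y$. For any such $w_0$, choose $y$ with $r(w,y)=r(w_0,y_0)$, and then $y'$ with $r(y,y')=s$ and $r(w,y')=r(w_0,y_0')$. This makes \eqref{eq.dist} as large as we wish.

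We now choose hyperplanes $H_i=H(y_i,y_i')$ inductively. Given $H_1,\dots,H_{i-1}$, pick a point in each non-empty intersection of some of them. By Claim 2 we can choose $H_i$ so as to miss all these points. Then the intersection of any $j$ of the $H_i$ is empty or has codimension $j$. So no point of $V$ lies on more than $\dim V$ of them.

By Claim 1, no $z\in X$ lies in more than $\dim V$ of the sets $Z(y_i,y_i')$. Therefore
\[
\sum_{i=1}^Lc(y_i,y_i')\le\dim V\quad\text{for all }L.
\]
This is absurd, since all the terms equal the positive value of $c$ on $s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr.sep}]
Let $N$ be the equivalence relation generated by the invariant relation $\{c>0\}$. Each color in $N$ is contained in a composition of finitely many colors on which $c>0$. So $N$ is elliptic by Lemma~\ref{le.bisect}.

It is also normal. Suppose that $c(x,x')>0$ and $y\in xs$. If $r(x,z)=r(x',z)$, there is a $y'\in x's$ with $r(y',z)=r(y,z)$. Thus
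\[
Z(x,x')\subseteq\bigcup_{y'\in x's}Z(y,y').
\]
The union is finite, so $c(y,y')>0$ for some $y'\in x's$. Applying this along chains gives \eqref{eq.lift}.

By hypothesis $N$ is equality, so $\nu(Z(y,y'))=0$ whenever $y\ne y'$. The finitely many sets $Z(y,y')$ with distinct $y,y'\in B(x,k)$ then cannot cover $X$. For any $z$ outside them, $r(x,z)$ is $k$-separating.
\end{proof}

\subsection{Constructing isomorphisms}

\begin{lemma}\label{le.local}
Let $X$ and $X'$ be coherent graphs with the same parameters, and suppose that $r(x,z)=r(x',z')$ is $3k$-separating. Then there is a color-preserving bijection $\sigma:B(x,k)\to B(x',k)$ with $r(\sigma y,z')=r(y,z)$ for all $y$. In particular $\sigma x=x'$.
\end{lemma}
\begin{proof}
For $y\in B(x,k)$ there is a point $\sigma y\in B(x',k)$ with $r(\sigma y,z')=r(y,z)$, and it is unique. By symmetry $\sigma$ is a bijection.

Let $y_1,y_2\in B(x,k)$. Since $r(\sigma y_1,z')=r(y_1,z)$, there is a point $w$ with
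\[
r(\sigma y_1,w)=r(y_1,y_2),\qquad r(w,z')=r(y_2,z).
\]
It lies in $B(x',3k)$, so $w=\sigma y_2$. Thus $\sigma$ preserves colors.
\end{proof}

\begin{corollary}\label{cor.global}
Let $X$ and $X'$ be coherent graphs with the same parameters, having $k$-separating colors for all $k$. If $r(x,y)=r(x',y')$, there is a color-preserving bijection $X\to X'$ taking $(x,y)$ to $(x',y')$.
\end{corollary}
\begin{proof}
For $k\ge d(x,y)$ choose $z$ such that $r(x,z)$ is $3k$-separating. Then choose $z'$ with $r(x',z')=r(x,z)$ and $r(y',z')=r(y,z)$. The map of Lemma~\ref{le.local} takes $(x,y)$ to $(x',y')$. Balls are finite, so a subsequence of these maps converges pointwise as $k\to\infty$.
\end{proof}

\subsection{Finiteness of the blocks}

\begin{lemma}\label{le.radical}
Every coherent graph $X$ has a normal elliptic invariant equivalence relation $N$ such that equality is the only such relation on $X/N$.
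\end{lemma}
\begin{proof}
These relations are closed under unions of chains, because there are finitely many colors of each length. Let $N$ be a maximal one. Let $\ol L$ be such a relation on $X/N$, and let $L\supseteq N$ be its preimage. Then $L$ is invariant. It is normal, since $xs$ maps onto $\ol x(NsN)$. It suffices to prove that $L$ is elliptic.

Let $Y$ be a block of $L_k$. Regard it as a connected graph, whose edges are the pairs of distinct points of $Y$ at distance at most $k$ in $X$. The image of $Y$ in $X/N$ lies in a block of $\ol L_k$, so $Y$ meets only finitely many blocks of $N$, say $m$. Since $N$ is normal, edges lift for the quotient of $Y$ by $N$. Hence, for any $x\in Y$, every point of $Y$ is at most $m$ steps away from $Y\cap\ol x$.

Take a path in $Y$ between two points of $Y\cap\ol x$, and replace each of its interior vertices by a point of $Y\cap\ol x$ at most $m$ steps away. This shows that $Y\cap\ol x$ lies in one block of $N_{(2m+1)k}$, and so is finite. Therefore $Y$ is finite.
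\end{proof}

\begin{lemma}\label{le.milnor}
Let $X$ be a coherent graph of polynomial growth, and let $N$ be a normal invariant equivalence relation such that $X/N$ is coarsely simply connected. Then $N=N_k$ for some $k$.
\end{lemma}
\begin{proof}
We first show that $N_k=N_{k+2}$ for arbitrarily large $k$. Otherwise there is a $k_0$ such that, with $k_j=k_0+2j$, the inclusions $N_{k_j}\subset N_{k_{j+1}}$ are all strict. Put $\rho_j=k_1+\dots+k_j$ and
\[
A_j(x)=xN_{k_j}\cap B(x,\rho_j).
\]
The size of $A_j(x)$ does not depend on $x$. There is a point $y\in xN\setminus xN_{k_j}$ with $d(x,y)\le k_{j+1}$, and then $A_j(x)$ and $A_j(y)$ are disjoint subsets of $A_{j+1}(x)$. So $|B(x,\rho_j)|\ge2^j$. Since $\rho_j=O(j^2)$, this contradicts polynomial growth.

Let $\ell\ge1$ be a constant of coarse simple connectedness for $X/N$, and choose $k\ge2\ell$ with $N_k=N_{k+2}$. In \eqref{eq.lift}, if $d(x,x')\le k$ and $s$ has length $1$, then $d(y,y')\le k+2$. Hence edges lift for $N_k$ as well as for $N$.

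Consider the map $\pi:X/N_k\to X/N$. It sends balls onto balls. Two points in a ball of radius $\ell$ of $X/N_k$ have representatives at distance at most $k$, so $\pi$ is injective on such balls. Thus $\pi$ is a covering of graphs, and closed paths of length at most $\ell$ lift to closed paths. It therefore extends to a connected covering of a simply connected complex, and is bijective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.scheme}]
Take $N$ from Lemma~\ref{le.radical}. Then $\ol X$ is a coherent graph of polynomial growth. Proposition~\ref{pr.sep} gives (1), and Corollary~\ref{cor.global} gives (2) and (4).

In particular $\ol X$ is vertex-transitive, and Theorem~\ref{th.trof} provides a partition of $\ol X$. Let $G_0$ be the normal subgroup of $G$ that stabilizes each of its blocks. The orbit equivalence relation of $G_0$ has finite blocks. It is preserved by $G$, and hence is invariant by (2). It is normal: in \eqref{eq.lift}, if $x'=gx$ with $g\in G_0$, take $y'=gy$. By the choice of $N$ this relation is equality, so $G_0$ is trivial. Thus $G$ embeds in the group of Theorem~\ref{th.trof}, which proves (3).

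By (2) and (3), $\ol X$ is coarsely simply connected. Lemma~\ref{le.milnor} gives $N=N_k$ for some $k$. Since $N$ is elliptic, its blocks are finite.
\end{proof}

\section{Rigidity of quantum isometry groups}\label{se.quantum}

From now on quantum homogeneous graphs carry the coloring of Lemma~\ref{le.wl}.

\subsection{The main theorem}

\begin{theorem}\label{th.quantum}
Let $X$ be a quantum homogeneous graph of polynomial growth, and let $N$ and $G$ be as in Theorem~\ref{th.scheme}. For every quantum isometry $u$ of $X$, the quantum isometry $\ol u$ of $X/N$ is classical. More precisely, there are mutually orthogonal projections $e_g$, $g\in G$, summing to $1$, such that
\[
\ol u_{xy}=\sum_{g\in G,\ gx=y}e_g\qquad(x,y\in X/N).
\]
\end{theorem}

The one remaining ingredient is that separating colors force commutation.

\begin{lemma}\label{le.comm}
Let $X$ be a coherent graph with a $2k$-separating color, and let $u$ be a quantum isometry of $X$ preserving the coloring. If $d(x,y)\le k$, then $u_{xx'}$ and $u_{yy'}$ commute for all $x',y'$.
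\end{lemma}
\begin{proof}
Write $p=u_{xx'}$, $q=u_{yy'}$ and $s=r(x,y)$. We may assume that $r(x',y')=s$, since otherwise $pq=qp=0$. Choose $z$ such that $r(\cdot,z)$ is injective on $B(x,2k)$, and put $t_1=r(x,z)$, $t_2=r(y,z)$. That ball contains $xs$ and $ys^*$, so
\begin{equation}\label{eq.unique}
p^{t_1}_{s\,t_2}=p^{t_2}_{s^*t_1}=1.
\end{equation}
It suffices to prove that $pqe=qpe$ for each $e=u_{zz'}$.

Suppose first that $r(x',z')=t_1$ and $r(y',z')=t_2$. In the sum $pe=\sum_wp\,u_{yw}\,e$, a non-zero term must have $r(x',w)=s$ and $r(w,z')=t_2$. By \eqref{eq.unique} this forces $w=y'$, so $pe=pqe$. In the same way $qe=qpe$. Hence
\[
e(p-q)^2e=e(p-pq+q-qp)e=0.
\]
So $pe=qe$, and $pqe=qpe$.

Suppose next that $r(y',z')\ne t_2$. Then $qe=0$, and we must show that $qpe=0$. If $r(x',z')\ne t_1$, then $pe=0$. Otherwise there is a $w$ with $r(x',w)=s$ and $r(w,z')=t_2$, and necessarily $w\ne y'$. The first case gives $pe=u_{yw}e$, so $qpe=q\,u_{yw}\,e=0$. The case $r(x',z')\ne t_1$ is symmetric.
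\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.quantum}]
By Lemmas~\ref{le.wl} and~\ref{le.ubar}, $\ol u$ preserves the coloring of $X/N$. By Theorem~\ref{th.scheme}(1) and Lemma~\ref{le.comm}, it is classical.

Since $G$ has finite stabilizers, its elements are determined by their restrictions to some finite non-empty set $F\subseteq X/N$. Put $e_g=\prod_{w\in F}\ol u_{w,gw}$. By Remark~\ref{re.char}, a product $\prod_w\ol u_{w,\sigma w}$ over a finite set vanishes unless $\sigma$ extends to an element of $G$. Applied to $F$, this shows that the $e_g$ sum to $1$. Applied to $F\cup\{x\}$, it shows that $e_g\ol u_{xy}=0$ unless $gx=y$.
\end{proof}

\begin{corollary}\label{cor.infinite}
Let $X$ be a quantum homogeneous graph of polynomial growth.
\begin{enumerate}[(1)]
\item $X$ is quasi-isometric to a finitely generated nilpotent group, and $|B(x,k)|$ is bounded above and below by positive multiples of $k^a$ for some integer $a$.
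\item If $X'$ is quantum isometric to $X$, then $X$ and $X'$ have isomorphic quotients with finite blocks, both satisfying \eqref{eq.rough}.
\item Suppose that $X$ is a Cayley graph of a torsion-free virtually nilpotent group $\Gamma$. Then all quantum isometries of $X$ are classical, and every graph quantum isometric to $X$ is isomorphic to $X$.
\end{enumerate}
\end{corollary}
\begin{proof}
By \eqref{eq.rough}, $X$ is quasi-isometric to $X/N$ and hence to $G$. Together with the growth formula for nilpotent groups \cite{bass}, this gives (1).

In (2), $X'$ has the same parameters as $X$ by Lemma~\ref{le.wl}. So the colors that make up $N$ define a normal equivalence relation $N'$ on $X'$, with blocks of the same size. Now apply Lemma~\ref{le.quot} and Theorem~\ref{th.scheme}(4).

In (3), left translations preserve the canonical coloring, and hence $N$. So the block of the identity is a finite subgroup of $\Gamma$, and $N$ is equality. Apply Theorem~\ref{th.quantum} and (2).
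\end{proof}

\begin{remark}
Finitely many quantum orbits suffice for the quasi-isometry in (1). In that case $r(x,x)$ takes finitely many values. Let $X_0$ be one of its level sets. The distance from $x$ to $X_0$ depends only on $r(x,x)$, so it is bounded, say by $m$. Joining the points of $X_0$ at distance at most $2m+1$ gives a coherent graph quasi-isometric to $X$, to which Theorem~\ref{th.scheme} applies.
\end{remark}

\subsection{Uniform bounds}

\begin{theorem}\label{th.uniform}
For all $C,a>0$ there are $R$ and $M$ with the following property. Let $X$ be a quantum homogeneous graph, finite or infinite, with $|B(x,k)|\le Ck^a$ for $1\le k\le R$. Then there is an invariant equivalence relation $N$ on $X$ such that
\begin{enumerate}[(1)]
\item its blocks have cardinality and diameter at most $M$, and edges lift;
\item $\ol u$ is classical for every quantum isometry $u$ of $X$.
\end{enumerate}
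In particular $X/N$ is vertex-transitive.
\end{theorem}
\begin{proof}
The last assertion follows from (2) and Remark~\ref{re.char}. For the rest, suppose that $X_i$ is a counterexample with $R=M=i$. Choose base points $o_i\in X_i$ and a non-principal ultrafilter $\cU$. The word ``most'' refers to $\cU$.

Let $X$ consist of the sequences $(x_i)$ for which $d(o_i,x_i)$ is bounded for most $i$. Two sequences are identified if they agree for most $i$, and pairs are colored by sequences of colors, identified in the same way. For each $k$, the ball $B(o,k)$ around $o=(o_i)$ is isomorphic to $B(o_i,k)$ for most $i$. Likewise the colors of length at most $k$, with their numbers $p^v_{st}$, agree with those of $X_i$ for most $i$. So $X$ is a coherent graph of polynomial growth.

Take $N$ and $G$ from Theorem~\ref{th.scheme}. The relation $N$ is a finite union of colors; let $N^{(i)}$ be the corresponding union in $X_i$. Being an equivalence relation with blocks of a given size and diameter, for which edges lift, is a condition on finitely many numbers $p^v_{st}$. So $N^{(i)}$ satisfies (1) for most $i$. The coherent graphs $\ol X_i=X_i/N^{(i)}$ converge to $\ol X$ in the same sense. We will prove (2) for most $i$, which is a contradiction.

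Choose $\rho$ such that only the identity of $G$ fixes $B(\ol o,\rho)$ pointwise. There is then a $\rho'>\rho$ such that
\begin{equation}\label{eq.cont}
\parbox{.8\textwidth}{every color-preserving permutation of $B(\ol o,\rho')$ that fixes $B(\ol o,\rho)$ pointwise also fixes $B(\ol o,\rho+1)$ pointwise.}
\end{equation}
Otherwise a pointwise limit of counterexamples would be a non-trivial element of $G$ fixing $B(\ol o,\rho)$.

For most $i$, the graph $\ol X_i$ has a $4\rho'$-separating color and satisfies \eqref{eq.cont} at $\ol o_i$. Fix such an $i$. By Lemma~\ref{le.local}, \eqref{eq.cont} holds at every point of $\ol X_i$.

Let $u$ be a quantum isometry of $X_i$. For $x\in\ol X_i$, let $\cB_k(x)$ be the von Neumann algebra generated by the rows of $\ol u$ indexed by $B(x,k)$. By Lemma~\ref{le.comm}, $\cB_{\rho'}(x)$ is abelian. The projections
\[
e_\sigma=\prod_{y\in B(x,\rho')}\ol u_{y,\sigma y},\qquad\sigma:B(x,\rho')\to\ol X_i,
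\]
sum to $1$. If $e_\sigma\ne0$, then $\sigma$ preserves colors, and so is a bijection onto $B(\sigma x,\rho')$.

By \eqref{eq.cont}, two such bijections that agree on $B(x,\rho)$ also agree on $B(x,\rho+1)$. So for $y\in B(x,\rho+1)$, each $\ol u_{yy'}$ is a sum of projections of the form $\prod_{w\in B(x,\rho)}\ol u_{w,\sigma w}$. Thus $\cB_{\rho+1}(x)=\cB_\rho(x)$, and consequently $\cB_\rho(y)\subseteq\cB_\rho(x)$ for every neighbor $y$ of $x$. By connectedness all the algebras $\cB_\rho(x)$ coincide. This one abelian algebra contains every entry of $\ol u$.
\end{proof}

The proof gives no explicit values for $R$ and $M$. It does allow classical results on finite graphs to be carried over, as in the following.

\begin{corollary}\label{cor.tori}
Let $X_i$ be finite quantum homogeneous graphs with $|X_i|\to\infty$, all satisfying $|B(x,k)|\le Ck^a$ for $k\ge1$. After rescaling to diameter $1$, a subsequence converges in the Gromov--Hausdorff sense to a torus with an invariant Finsler metric.
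\end{corollary}
\begin{proof}
Benjamini, Finucane and Tessera \cite{bft} prove this conclusion for unbounded sequences of finite vertex-transitive graphs whose cardinality is polynomially bounded in terms of the diameter. Their theorem applies to the quotients given by Theorem~\ref{th.uniform}. By \eqref{eq.rough}, the rescaled $X_i$ have the same limits as these quotients.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex.defect}
There are finite vertex-transitive graphs $\Omega_0$ and $\Omega_1$ which are quantum isometric but not isomorphic \cite{amr,lmr}. Place a copy of $\Omega_1$ at $0\in\bZ$ and a copy of $\Omega_0$ at every other integer, and join all pairs of vertices lying in consecutive layers. The resulting graph $X$ has linear growth.

Use a quantum isometry $v$ from $\Omega_0$ to $\Omega_1$ to map layer $-1$ to layer $0$, its transpose to map layer $0$ to layer $1$, and the identity to shift all other layers. This is a quantum isometry of $X$. Its powers, together with the isometries of the individual layers, show that $X$ is quantum homogeneous.

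Two vertices lie in the same layer exactly when their spheres of radius $3$ coincide. So an ordinary isometry permutes the layers, and it must fix layer $0$. Hence all orbits of $\mathrm{Aut}(X)$ are finite.
\end{example}

The last example is a quantum counterpart of a construction of Cornulier \cite{corn}.

\begin{example}\label{ex.lamp}
Let $\Gamma$ be the first Grigorchuk group and let $\Omega$ be the infinite orbit considered by Bartholdi and Erschler \cite{be}. They show that
\[
W=\Big(\bigoplus_{\omega\in\Omega}A_\omega\Big)\rtimes\Gamma,\qquad A_\omega=\bZ/4,
\]
has intermediate growth. Let $X$ be the Cayley graph of $W$ for a generating set of $\Gamma$ together with the non-zero elements of one $A_\omega$. An edge at $(f,g)$ either changes $g$, or changes the value of $f$ arbitrarily at a single point determined by $g$.

Let $v$ be a non-classical quantum permutation of four points, and let $\omega\in\Omega$. Letting $v$ act on the coordinate $f(\omega)$, and leaving everything else alone, gives a quantum isometry $u$ of $X$.

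A partition of $X$ into finite blocks that is preserved by all isometries consists of the left cosets of a finite subgroup $F\le W$. Choose $\omega$ with $F\cap A_\omega$ trivial. The four points of $A_\omega$ then lie in distinct blocks, and $v$ is a submatrix of $\ol u$. So there is no invariant partition into finite blocks on which the quantum isometry group of $X$ acts classically.
\end{example}

\end{document}
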